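\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\nL}{\hat{\mathcal L}}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Transcendental functions with bounded postsingular set]{Thermodynamic formalism without growth conditions for transcendental functions with bounded postsingular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study transcendental entire and meromorphic functions with bounded postsingular set. Nothing is assumed about their order, the growth of their derivative, their tracts or their poles. Let $P(t)$ be the pressure of $-t\log|f'|$ and let $\Theta$ be the infimum of the parameters at which it is finite. For every hyperbolic function and every $t>\Theta$ we construct a weight in which the transfer operator is small outside a compact set. If also $P(t)>0$, we do the same for every function with finitely many singular values and bounded singular orbits, which may be recurrent. A Bowen type contraction in a positive cone then gives a spectral gap. We obtain a unique conformal measure, an equivalent invariant measure with exponential decay of correlations and the Central Limit Theorem, and real analyticity of the pressure. Examples show that neither restriction on $t$ can be dropped.
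\end{abstract}

\maketitle

\section{Introduction}

The thermodynamic formalism of hyperbolic rational maps goes back to Bowen \cite{Bow75} and Ruelle \cite{Rue82}. The transfer operator of $-t\log|f'|$ has a spectral gap, conformal and invariant measures exist and are unique, and the pressure is real analytic. A transcendental function has infinite degree and a non-compact Julia set, and here the theory was first developed for particular families \cite{Bar95,KU02,UZ04}. The most general results are due to Mayer and Urba\'nski. They treat hyperbolic meromorphic functions of finite order whose derivative has balanced growth \cite{MU10}, and hyperbolic entire functions with finitely many tracts under conditions on the geometry of these tracts \cite{MU20}. In each case the hypotheses supply an explicit metric in which the transfer operator can be estimated.

\medskip
Much less is known without such hypotheses. Bara\'nski, Karpi\'nska and Zdunik defined the pressure and proved Bowen's formula for all hyperbolic functions and for all functions with finitely many singular values \cite{BKZ12}. In partial answer to a question of Mauldin, they also constructed a conformal measure at a zero of the pressure when there are finitely many poles \cite{BKZ18}. These papers do not provide invariant measures or a spectral gap. For non-hyperbolic functions there are results on special families with escaping or non-recurrent singular orbits \cite{UZ07,MU10b}, and results obtained by inducing under additional assumptions \cite{Dob11,SU14}. For rational maps, Przytycki and Rivera-Letelier \cite{PRL11} proved that the pressure is real analytic, in particular wherever it is positive, however the critical points recur. To our knowledge two problems have thus remained open. Does the formalism hold for \emph{every} hyperbolic transcendental function? And does it survive, in the range of positive pressure, when hyperbolicity is lost?

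\medskip
The present paper answers the first question, and answers the second one for functions with finitely many singular values and bounded singular orbits. We rely on the method of Mayer and Urba\'nski for weakly positive transfer operators \cite{MU15}, which grew out of \cite{MU18}. Such an operator is bounded below only on compact sets, but it is small far away. Smallness yields uniform bounds and an invariant cone. Local positivity allows one to subtract a fixed truncated function from every iterate, as in Bowen's lemma. Sections~\ref{s:bounds} and~\ref{s:cone} adapt this argument.

\medskip
The new point is that smallness can always be arranged, by a weight built from the dynamics. Near infinity we use the Green function of the transfer operator at a \emph{smaller} parameter. Near the postsingular set we need to know that bounded orbits carry less than the full pressure. We prove this by counting the orbits that rarely reach a large scale, and by inserting detours into all the others. Green functions serve as weights for Markov shifts in \cite{CS09}. The count is close in spirit to that of bad pull-backs in \cite{PRL11}, and the insertion recalls Kesten's pattern theorem \cite{Kes63}.

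\medskip
We do not treat unbounded postsingular sets, which \cite{MU10} and \cite{UZ07} allow in their settings. We also do not treat non-hyperbolic functions at parameters with $P(t)\le0$, or the variational principle.

\section{Preliminaries: Singular Values and Inverse Branches}

Let $f:\C\to\hat\C$ be a transcendental meromorphic function, possibly entire. By $J$ we denote the part of its Julia set lying in $\C$. This set is closed and unbounded, $f^{-1}(J)\subset J$, and repelling periodic points are dense in it \cite{Ber93}. Let $S$ be the closure in $\C$ of the set of finite critical and asymptotic values, and let $Q$ be the closure of $\bigcup_{n\ge0}f^n(S)$.

\begin{dfn}
The function $f$ is called admissible if
\begin{enumerate}
\item all iterates are finite on $S$ and $Q$ is compact in $\C$, and
\item there is a finite set $S_1\subset S$ such that the closure of the forward orbit of $S\setminus S_1$ is disjoint from $J$.
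\end{enumerate}
It is called hyperbolic if (1) holds and $Q\cap J=\emptyset$.
\end{dfn}

\noindent Hyperbolic functions are admissible, and so are all functions with finite $S$ and bounded singular orbits. From now on $f$ is admissible. Then $f$ is holomorphic near $Q$ and $f(Q)\subset Q$. Hence all branches of all $f^{-n}$ are univalent on every simply connected domain disjoint from $Q$, and they omit $Q$. We fix $R_0$ with $Q\subset\{|z|<R_0\}$ and put
$$
X=J\setminus Q,\qquad d(z)=\dist(z,Q),\qquad R=2R_0,\qquad D=\{|z|\le R\}.
$$
Note that $f^{-1}(X)\subset X$. A \emph{backward orbit} is a sequence $(z_i)$ with $f(z_{i+1})=z_i$. The letters $C,c$ denote positive constants that may change from line to line.

We use two classical facts, see \cite{Ber93,RS99}.

\begin{fact}\label{f:cover}
Let $\Delta\subset\hat\C$ be a round disk with center $v$ such that $\Delta^*=\Delta\setminus\{v\}$ is a subset of $\C\setminus S$. Then every component $U$ of $f^{-1}(\Delta)$ is simply connected. The map $f|_U$ is either a universal covering of $\Delta^*$ or, in conformal coordinates, the map $\zeta\mapsto\zeta^m$ of the unit disk.
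\end{fact}

\noindent Write $\sigma_U$ for the density of the hyperbolic metric of curvature $-1$. Suppose that $y=f(z)\in\Delta^*$ has modulus $e^{-x}$ when $(\Delta,v)$ is identified with the unit disk and its center. A computation in the two models gives
\begin{equation}\label{e:pick}
\frac{x}{\sinh x}\,\sigma_{\Delta^*}(y)\le\frac{\sigma_U(z)}{|f'(z)|}\le\sigma_{\Delta^*}(y).
\end{equation}
By Koebe's theorems, a simply connected domain $U\subset\C\setminus Q$ satisfies $\sigma_U\ge1/(2d)$, and $\log\sigma_U$ is $2$-Lipschitz for the hyperbolic metric of $U$.

\begin{fact}\label{f:blow}
The set $E$ of points of $\C$ with finite full backward orbit has at most two elements, and $f^{-1}(E)\subset E\subset S$. If an open set $U$ meets $J$ and $K\subset\C\setminus E$ is compact, then $K\subset f^n(U)$ for all large $n$. Here $f^n$ is applied wherever it is defined.
\end{fact}

\section{Preliminaries: Function Spaces and Distortion}

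Let $k$ be the distance on $\C\setminus Q$ given by the metric $|dz|/d(z)$, with $k=\infty$ between different components. Its closed balls are compact. The derivative in this metric is
$$
\|Df^n(z)\|=|(f^n)'(z)|\,d(z)/d(f^n(z)).
$$
A positive function $G$ is \emph{log-Lipschitz} if $|\log G(w)-\log G(w')|\le Ck(w,w')$. A positive function on $X$ is \emph{regular} if this holds whenever $k(w,w')\le4$.

For $0<\alpha\le1$, let $\cH_\alpha$ be the space of functions on $X$ with finite norm $\|g\|_\alpha=\|g\|_\infty+v_\alpha(g)$, where
$$
v_\alpha(g)=\sup_{0<k(w,w')\le1}\frac{|g(w)-g(w')|}{k(w,w')^\alpha}.
$$
It contains all functions that are $\alpha$-H\"older in the spherical metric.

\begin{lem}\label{l:koebe}
If $f^n(z)\in\C\setminus Q$, then $\|Df^n(z)\|\ge1/4$. If $\ell=k(w,w')<\infty$, then lifting a geodesic gives a bijection $z\mapsto z'$ from $f^{-n}(w)$ onto $f^{-n}(w')$ such that
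$$
\Big|\log\frac{\|Df^n(z)\|}{\|Df^n(z')\|}\Big|\le9\ell,\qquad
k(z,z')\le\ell\,\min\big\{4,\;e^{9\ell}\|Df^n(z)\|^{-1}\big\}.
$$
\end{lem}

\begin{proof}
A branch $g$ of $f^{-n}$ is univalent on $B(w,d(w))$ and omits $Q$. Hence $|g'(w)|d(w)\le4d(g(w))$ and $|g''(w)/g'(w)|\le4/d(w)$. So $\log|g'|$, $\log d$ and $\log d\circ g$ are locally Lipschitz for $k$, with constants $4$, $1$ and $4$. Integrate along the geodesic.
\end{proof}

The next estimate is that of Eremenko--Lyubich and Rippon--Stallard \cite{EL92,RS99}.

\begin{lem}\label{l:infty}
If $R_0<|f(z)|<\infty$, then $\|Df(z)\|\ge\frac14\log(|f(z)|/R_0)$.
\end{lem}

\begin{proof}
Apply \eqref{e:pick} with $\Delta^*=\{R_0<|w|<\infty\}$. The component $U$ omits $Q$, so $\sigma_U\ge1/(2d)$. Finally, $d(w)\le2|w|$ on $\Delta^*$.
\end{proof}

\begin{lem}\label{l:shrink}
Let $K\subset X$ be compact.
\begin{enumerate}
\item $\sup\{\|Df^n(z)\|^{-1}:\ z,f^n(z)\in K\}\to0$ as $n\to\infty$.
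\item The sums $\sum_{i:\,z_i\in K}\|Df^i(z_i)\|^{-1}$ are bounded uniformly over all backward orbits in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, Koebe's theorem gives a disk that meets $J$ and is mapped into a fixed bounded set by infinitely many iterates. This contradicts Fact~\ref{f:blow}. Now take $N$ such that the supremum in (1) is at most $1/2$ for $n\ge N$. By the chain rule and Lemma~\ref{l:koebe}, the terms of the sum in (2), numbered $j=0,1,\dots$, are at most $16\cdot2^{-\lfloor j/N\rfloor}$.
\end{proof}

\section{Transfer Operators, Pressure and Weights}

For $t>0$ and $w\in\C\setminus Q$ put
$$
L_tG(w)=\sum_{f(z)=w}\|Df(z)\|^{-t}G(z),\qquad u_t(z)=\Big(\frac{d(z)}{1+|z|^2}\Big)^t.
$$
The function $u_t$ is bounded and log-Lipschitz, and $u_t\le Cu_s$ for $s<t$.

\begin{lem}\label{l:rate}
Let $G$ be log-Lipschitz on $X$. Then
$$
\lambda(t,G)=\limsup_{n\to\infty}(L_t^nG(w))^{1/n}\in(0,\infty]
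$$
does not depend on $w\in X$. If $\lambda(t,G)<\lambda'<\infty$ and $K\subset X$ is compact, then $L_t^nG\le C_K\lambda'^{\,n}$ on $K$ for all $n\ge0$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:koebe}, the values of $L_t^nG$ on a $k$-ball of radius one are comparable, uniformly in $n$. Given $w,w'\in X$, Fact~\ref{f:blow} yields for every large $N$ a point of $f^{-N}(w)$ in this ball about $w'$. So $L_t^{n+N}G(w)\ge c_NL_t^nG(w')$ for all $n$. This gives independence of $w$ and the bound. Positivity is seen at a repelling periodic point in $X$.
\end{proof}

Let $f^*$ denote the spherical derivative. Since $L_t^nu_t(w)=u_t(w)\sum_{f^n(z)=w}(f^n)^*(z)^{-t}$, the number
$$
P(t)=\log\lambda(t,u_t)
$$
is the topological pressure of \cite{BKZ12}. It is non-increasing in $t$ by Lemma~\ref{l:koebe}. Also $P(2)\le0$, because the preimages of a small disk are disjoint and the sphere has finite area. Set
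$$
\Theta=\inf\{t>0:P(t)<\infty\},\qquad\delta=\inf\{t>0:P(t)\le0\},
$$
so that $\Theta\le\delta\le2$. If $f$ is hyperbolic or $S$ is finite, then $\delta$ is the hyperbolic dimension of $f$ by \cite{BKZ12}.

The following notion replaces the conditions imposed on the potential in \cite{MU15}.

\begin{dfn}\label{d:weight}
A regular function $W$ on $X$ is a weight for $t$ if the following holds, where $\cL g=W^{-1}L_t(Wg)$.
\begin{itemize}
\item[(A)] There is $t'\in(0,t)$ such that $W\ge cu_{t'}$ and $L_{t'}W\le CW$.
\item[(B)] There are a compact set $K\subset X$ and $\theta\in(0,1)$ such that $\cL\one\le\theta\lambda_t$ on $X\setminus K$, where $\lambda_t=\lim_n\|\cL^n\one\|_\infty^{1/n}$.
\end{itemize}
\end{dfn}

\noindent By (A) and Lemma~\ref{l:koebe}, $\cL$ is a bounded operator on the space $C_b(X)$ of bounded continuous functions. Its spectral radius is $\lambda_t\ge e^{P(t)}>0$.

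\section{Conformal Measures and Main Theorems}

A Borel probability measure $m$ on $X$ is called \emph{$t$-conformal} if
$$
\int\sum_{f(z)=w}f^*(z)^{-t}g(z)\,dm(w)=e^{P(t)}\int g\,dm
$$
for all Borel functions $g\ge0$. This means that almost every orbit stays in $X$ and that the Jacobian of $m$ is $e^{P(t)}(f^*)^t$.

\begin{thm}\label{t:1}
Let $f$ be admissible and let $t>\Theta$. Suppose that $f$ is hyperbolic or that $P(t)>0$. Then there exists a weight $W$ for $t$, and there exists exactly one $t$-conformal measure $m_t$.
\end{thm}

\begin{thm}\label{t:2}
Under the same hypotheses, $\lambda_t=e^{P(t)}$. Let $\nu$ be the probability measure proportional to $(W/u_t)\,m_t$ and let $0<\alpha\le1$. There are a strictly positive $\rho\in\cH_\alpha$ and constants $B>0$, $\vartheta\in(0,1)$ such that
$$
\big\|e^{-nP(t)}\cL^ng-\nu(g)\rho\big\|_\alpha\le B\vartheta^n\|g\|_\alpha\qquad\text{for all }g\in\cH_\alpha,\ n\ge0.
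$$
\end{thm}

\begin{cor}\label{c:stoch}
The measure $\mu_t=\rho\nu$ is the only invariant probability measure absolutely continuous with respect to $m_t$, and it is equivalent to $m_t$. For bounded measurable $g$ and for $h\in\cH_\alpha$,
$$
\Big|\int(g\circ f^n)\,h\,d\mu_t-\int g\,d\mu_t\int h\,d\mu_t\Big|\le C\vartheta^n\|g\|_\infty\|h\|_\alpha.
$$
If $h$ is real with mean zero, then $n^{-1/2}\sum_{j<n}h\circ f^j$ converges in distribution to a centered, possibly degenerate, normal law.
\end{cor}

\begin{thm}\label{t:3}
The pressure of an admissible function is real analytic on $(\Theta,\delta)$. The pressure of a hyperbolic function is real analytic on $(\Theta,\infty)$.
\end{thm}

For hyperbolic functions these results leave out a single parameter at which the pressure can be finite, namely $\Theta$. At this parameter they can fail.

\begin{thm}\label{t:4}
There is a hyperbolic meromorphic function with $\Theta=1$ and $P(1)=0$ for which every $1$-conformal measure is carried by the escaping set. In particular, no invariant probability measure is absolutely continuous with respect to such a measure.
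\end{thm}

\noindent A hyperbolic entire function without a conformal measure on its radial Julia set was found in \cite{MZ21}. The point of Theorem~\ref{t:4} is that this can happen at a zero of the pressure.

\section{Examples}

\subsection{The exponential and sine families}
Let $f(z)=ae^z$ or $f(z)=a\sin z$, with any $a\ne0$ for which the singular orbits are bounded. Recurrent critical points, indifferent cycles and infinitely renormalizable dynamics are all allowed. With $w=f(z)$ we have $|f'(z)|=|w|$, respectively $|f'(z)|^2=|w-a||w+a|$. In both cases $|f'(z)|\ge d(w)$, so
$$
\|Df(z)\|^{-1}\le\min\{4,1/d(z)\}.
$$
The preimages of $w$ form at most two arithmetic progressions with step of length $2\pi$. Hence $L_t\one$ is bounded for $t>1$, and $\Theta\le1$. On the other hand, entire functions with bounded $S$ have hyperbolic dimension greater than one \cite{BKZ09}. So our theorems apply on the non-empty interval $(1,\delta)$.

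\subsection{A parabolic function}
For $f(z)=e^{z-1}$, a point $w>1$ lies in $X$ and its real backward orbit tends to the parabolic fixed point $1$. The derivative along this orbit grows subexponentially, so $P\ge0$. Thus $P$ vanishes on $[2,\infty)$ and is positive on $(1,\delta)$. It is not analytic on $(1,\infty)$, which shows that the hypothesis $P(t)>0$ cannot be dropped.

\subsection{The endpoint}
We use a series of the kind considered in \cite{BK12}.

\begin{proof}[Proof of Theorem~\ref{t:4}]
Let $\ep_j=2^{-j-4}$, $v_1=1$ and $v_{j+1}=\ep_jv_j/4$. Let $M$ be a large absolute constant. For $j=1,2,\dots$, first choose an integer $N_j\ge M/\ep_j$ and a number $a_j\ge\max\{M/\ep_j,1/v_j,100a_{j-1}\}$, where $a_0=0$, such that
\begin{equation}\label{e:down}
2\sum_{l<j}(a_j/2)^{-1/m_l}v_l\le\ep_jv_j.
\end{equation}
Then choose an integer $m_j$ with $N_j2^{-m_j}\le2^{-j}/10$ and $(2a_j)^{-1/m_j}\ge1-\ep_j$. Put $r_j=(1-4\ep_j)a_j/N_j$ and
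$$
f(z)=\sum_{j\ge1}\ \sum_{p:\ p^{N_j}=a_j^{N_j}}\Big(\frac{r_j}{z-p}\Big)^{m_j}.
$$
The disks $B(p,2r_j)$ are disjoint. Outside them $|f|\le1/10$. On each of them $f$ differs from its own term by a holomorphic function bounded by $1/10$. So for $|w|\ge2$ the equation $f(z)=w$ has exactly $m_j$ solutions in each $B(p,r_j)$, and no others. By Cauchy's estimate they are simple and satisfy
$$
|f'(z)|=m_jr_j^{-1}|w|^{1+1/m_j}\big(1+O(1/|w|)\big).
$$
Every curve tending to infinity leaves the disks again and again. Therefore $S\subset\{|w|\le2\}$. As $f$ maps $\{|z|\le3\}$ into $\{|z|\le1/10\}$, it is hyperbolic. Its Julia set is the union of the parts $J_j$ lying in the disks $B(p,r_j)$ of level $j$. For $w\in J$ and $t\le1$,
$$
L_t\one_{J_j}(w)=(N_jm_j)^{1-t}(1-4\ep_j)^t\,|w|^{-t/m_j}\Big(1+O\Big(\frac1{N_j}+\frac1{a_j}+\frac1{|w|}\Big)\Big).
$$
For large $M$ the last factor is always at most $2$, and it is within $\ep_j$ of $1$ when $w\in J_j$. Keeping only orbits in $J_j$ and letting $j\to\infty$, we get $P(1)\ge0$ and $P(t)=\infty$ for $t<1$.

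Let $G=v_j$ on $J_j$. By \eqref{e:down} and since $2\sum_{l>j}v_l\le\ep_jv_j$, we have on $J_j$
$$
L_1G\le(1-3\ep_j)v_j+\ep_jv_j+\ep_jv_j=(1-\ep_j)G.
$$
As $u_1\le CG$, it follows that $P(1)=0$ and $\Theta=1$. Moreover $\sum_nL_1^n(G-L_1G)\le G$, so $\sum_nL_1^n\one_K\le C_KG$ for every compact $K\subset J$.

If $m$ is $1$-conformal, then $\tilde m=m/u_1$ is locally finite and $L_1^*\tilde m=\tilde m$. Hence
$$
\sum_n\tilde m\big(K\cap f^{-n}(K)\big)=\int_K\sum_nL_1^n\one_K\,d\tilde m<\infty.
$$
By the Borel--Cantelli lemma, almost every orbit tends to infinity. The last assertion follows from Poincar\'e recurrence.
\end{proof}

\section{The Pressure of Bounded Orbits}\label{s:gap}

Fix $\Theta<s<t$ and $\beta>e^{P(s)}$, and define the Green function
$$
V=\sum_{n\ge0}\beta^{-n}L_s^nu_s.
$$
It is finite on $X$ by Lemma~\ref{l:rate}. By Lemma~\ref{l:koebe} it is then finite and log-Lipschitz on all components of $\C\setminus Q$ that meet $J$, in particular on $\{|z|>R_0\}$. Clearly $L_sV\le\beta V$. Lemmas~\ref{l:koebe} and~\ref{l:infty} now give
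\begin{equation}\label{e:V}
L_tV\le CV\qquad\text{and}\qquad L_tV(w)/V(w)\to0\ \text{ as }|w|\to\infty.
\end{equation}

Let $\chi:\C\to[0,1]$ be Lipschitz, equal to $0$ for $|z|\le3R_0/2$ and to $1$ for $|z|\ge R$. Put
$$
F=u_t+\chi V,\qquad\tilde F=F/d^{\,t}=(1+|z|^2)^{-t}+\chi V/d^{\,t}.
$$
The function $\log\tilde F$ is Lipschitz on $\C$ for the metric $|dz|/(1+|z|)$. So $F$ is log-Lipschitz and bounded on bounded sets. We have $u_t\le F\le CV$, and $F\ge V$ outside $D$. Hence $\lambda:=\lambda(t,F)$ satisfies $e^{P(t)}\le\lambda<\infty$. This section is devoted to the following result.

\begin{prop}\label{p:gap}
If $P(t)>0$, then there is $\kappa_0<\lambda$ such that, for every compact $K\subset X$ and all $n$, we have $(\one_DL_t)^nF\le C_K\kappa_0^n$ on $K$.
\end{prop}

We first control a single step backwards from a point close to $Q$.

\begin{lem}\label{l:step}
$L_tF(y)\le C(1+|\log d(y)|)^C$ for all $y\in X\cap D$.
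\end{lem}

\begin{proof}
Since $J\cap D$ is compact and $L_tF$ is locally bounded on $X$, it suffices to work near a point $v\in J\cap Q$. Choose $R'\in(R,R+1)$ such that $f\ne v$ on the circle $|z|=R'$. Take $\Delta=B(v,2\ep)$ so small that it misses the image of this circle and that $\Delta^*\cap S=\emptyset$. The latter is possible by admissibility.

A point $y\in\Delta\cap X$ has boundedly many preimages inside the circle, and each contributes a bounded amount to $L_tF(y)$. Every other preimage $z$ lies in a component $U$ of $f^{-1}(\Delta)$ contained in $\{|z|>R'\}$. It contributes at most $C\|Df(z)\|^{-s}V(z)$.

Fix $y_0\in\Delta\cap X$; if there is none, there is nothing to prove. Let $y\in X$ with $|y-v|=2\ep e^{-x}<\ep$. Join $y_0$ to $y$ by a path in $\Delta^*$ of hyperbolic length at most $\log(1+x)+C$. Lifting it pairs the preimages $z_0$ of $y_0$ with the preimages $z$ of $y$ in each $U$. By \eqref{e:pick}, the lifts are no longer than this in the hyperbolic metric of $U$. Since $1/d\le2\sigma_U$, the quantities $V$, $d$ and $\sigma_U$ change along a lift by at most a factor $C(1+x)^C$. Using both sides of \eqref{e:pick} and $d(y)\le|y-v|$, we get
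$$
\frac{d(y)}{|f'(z)|}\le\frac{1}{x\,\sigma_U(z)}\le\frac{C(1+x)^C}{\sigma_U(z_0)}\le\frac{C(1+x)^C}{|f'(z_0)|},
$$
with constants independent of $U$. So the outer preimages contribute at most $C(1+x)^CL_sV(y_0)$. Finally $x\le\log(2\ep/d(y))$.
\end{proof}

By an \emph{$n$-chain} we mean a backward orbit $(z_0,\dots,z_n)$ in $X$ with $z_i\in D$ for $i<n$. Given $r>0$, an index $i<n$ is called \emph{free} if $\dist(z_i,E)\ge r$ and the branch of $f^{-(n-i)}$ sending $z_i$ to $z_n$ is holomorphic on $B(z_i,r)$.

\begin{lem}\label{l:count}
For every $\ep>0$ there is $\eta>0$ such that the following holds for all small $r$. The $n$-chains with given $z_0$ and fewer than $\eta n$ free indices have at most $Ce^{\ep n}$ different truncations $(z_0,\dots,z_{n-1})$, with $C$ independent of $z_0$.
\end{lem}

\begin{proof}
Let $b$ bound the number of preimages in $D$ of any point, and let $q$ be the number of critical points in $D$. Fix a large integer $\ell_0$. We take $r$ small in terms of $\ell_0$, and smaller than the distance from $J$ to the orbit of $S\setminus S_1$. It suffices to count the sequences $(z_0,\dots,z_{n-3})$. We cut $[0,n-3]$ into consecutive blocks, truncating the last one. The block that starts at $i$ is defined as follows.

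(a) If $i$ is free, the block is $[i,i+1]$. Given $z_i$, there are at most $b$ possibilities for it.

(b) If $\dist(z_i,E)<r$, the block is $[i,i+\ell_0]$. Since $f^{-1}(E)\subset E$ and $D$ is compact, its points and the next two lie close to a backward orbit in $E\cap J$. As $\#E\le2$, a point of $E$ having a second preimage is periodic. So the block follows a cycle in $J$, near which $f$ is locally injective. It is therefore determined by $z_i$.

(c) Otherwise, let $\ell\ge0$ be maximal such that the branch $g$ of $f^{-\ell}$ sending $z_i$ to $z_{i+\ell}$ is holomorphic on $B=B(z_i,r)$. Then $i+\ell<n$, and the block is $[i,i+\ell+1]$. The simply connected domain $g(B)$ contains some $v\in S$, by maximality. Since $f^\ell(v)\in B$, we have $v\in S_1$. The branch $g$ is determined by the relation $g(f^\ell(v))=v$. So, given $z_i$, $\ell$ and $v$, there are at most $b$ possibilities for the block.

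Call an untruncated block of type (c) \emph{short} if $\ell<\ell_0$. We claim that for small $r$ there are never $q+1$ consecutive short blocks. Suppose otherwise and let $r\to0$. Along a subsequence the lengths of these blocks are constant, and their points converge to a backward orbit $(\zeta_j)$ in $J\cap D$. For each block $[i,i+\ell+1]$, one of $\zeta_{i+1},\dots,\zeta_{i+\ell+1}$ is critical. Indeed, otherwise the branch of $f^{-(\ell+1)}$ would be holomorphic on a fixed neighborhood of $\zeta_i$, contrary to the maximality of $\ell$. So some critical point occurs twice and is periodic. This is impossible in $J$, and the claim follows.

Fewer than $\eta n$ blocks have type (a), and at most $n/\ell_0$ have length at least $\ell_0$. Hence there are at most $n'=(q+1)(\eta n+n/\ell_0+2)$ blocks. Recording their endpoints, types, singular values and last points, and the value of $\ell$ for the final block, we find at most
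$$
n\sum_{j\le n'}\binom nj\big(3b(1+\#S_1)\big)^j
$$
sequences. This is at most $Ce^{\ep n}$ when $\eta$ and $1/\ell_0$ are small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
For $w\in K\cap D$, the value $(\one_DL_t)^nF(w)$ is the sum over all $n$-chains with $z_0=w$ of
$$
\|Df^n(z_n)\|^{-t}F(z_n)=d(w)^t\,\omega,\qquad\omega:=|(f^n)'(z_n)|^{-t}\tilde F(z_n).
$$
As $\lambda\ge e^{P(t)}>1$, we can fix $\ep>0$ with $e^\ep<\lambda$. Take $\eta$ and $r$ from Lemma~\ref{l:count}. Fix two distinct periodic cycles of $f$, and let $r$ be so small that every disk of radius $r$ misses one of them.

\medskip\noindent\emph{Chains with fewer than $\eta n$ free indices.}
Since $f$ is holomorphic near $Q$ and $f(Q)\subset Q$, we have $d(f(z))\le Cd(z)$ whenever $z,f(z)\in D$. So $d(z_{n-1})\ge C^{-n}d(w)$. By Lemmas~\ref{l:koebe}, \ref{l:step} and~\ref{l:count}, these chains contribute at most $C_Kn^Ce^{\ep n}$.

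\medskip\noindent\emph{Chains with at least $\eta n$ free indices.}
Let $i$ be free. For $i<l\le n$, the branch $g_{i,l}$ sending $z_i$ to $z_l$ is univalent on $B(z_i,r)$ and omits one of the two cycles. By Koebe's theorem, $|g_{i,l}'(z_i)|\le C(1+|z_l|)/r$. Hence there is $r'\in(0,1)$, independent of the chain, such that for all $\zeta\in B(z_i,r')$
\begin{equation}\label{e:pert}
|g_{i,l}'(\zeta)|\ge\tfrac12|g_{i,l}'(z_i)|,\qquad
|g_{i,l}(\zeta)-z_l|\le
\begin{cases}\min\{1,r/2\},&l<n,\\ (1+|z_n|)/2,&l=n.\end{cases}
\end{equation}

Let $Y=\{y\in J:|y|\le R+1,\ \dist(y,E)\ge r/2\}$. There is $N$ such that, for all $y\in Y$ and $z\in J\cap D$, some backward orbit $y=y_0,\dots,y_N$ has these properties: it contains a point of modulus greater than $R+1$, it ends in $B(z,r')$, and $|(f^N)'(y_N)|\le C$. We call it a \emph{detour} from $y$ to $z$.

To construct detours, take a disk $B_0$ that meets $J$ and has closure in $\{|z|>R+1\}$. Cover $J\cap D$ by finitely many disks $B$ of radius $r'/2$ centered in $J\cap D$. By Fact~\ref{f:blow}, there are $N_1,N_2$ with $Y\subset f^{N_1}(B_0)$ and $\overline{B_0}\subset f^{N_2}(B)$ for all these $B$. The iterates are open maps. So the inclusions persist when the disks on the right are replaced by suitable compact subsets near which the iterates are holomorphic. The derivatives are bounded there, and we take $N=N_1+N_2$.

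Now take a chain and a set $I=\{i_1<\dots<i_j\}$ of its free indices. We build a backward orbit of $w$ of length $n+Nj$. Follow the chain up to $z_{i_1}$, and make a detour from $z_{i_1}$ to $z_{i_1}$. Continue from its endpoint with the branches $g_{i_1,l}$, $l\le i_2$. By \eqref{e:pert} we arrive at a point of $Y$. Make a detour from this point to $z_{i_2}$, continue with the branches $g_{i_2,l}$, and so on. By \eqref{e:pert} and the Lipschitz property of $\log\tilde F$, the new orbit has weight $\omega'\ge c^{j+1}\omega$.

The new orbit and $I$ together determine the chain. Indeed, $z_0,\dots,z_{i_1}$ are unchanged, the branch $g_{i_1,i_2}$ on $B(z_{i_1},r)$ is determined by its value at one point, and we continue inductively. Next, apart from the last point, all points of the new orbit of modulus greater than $R+1$ lie in detours, and each detour contains one. This leaves at most $N^2j$ positions at which a detour can start. So the new orbit determines $I$ up to $2^{N^2j}$ possibilities.

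Let $j=\lfloor\gamma n\rfloor$ with $0<\gamma<\eta$. Each chain admits at least $(\eta/\gamma)^j$ sets $I$. By Lemma~\ref{l:rate}, for every $\lambda'\in(\lambda,\lambda+1)$,
$$
(\eta/\gamma)^jc^{j+1}2^{-N^2j}\sum\omega\le d(w)^{-t}L_t^{n+Nj}F(w)\le C_K\lambda'^{\,n+Nj}.
$$
Choose $\gamma$ so small that $(\eta/\gamma)\,c\,2^{-N^2}\ge2(\lambda+1)^N$. This choice depends on neither $K$ nor $\lambda'$, and it gives $\sum\omega\le C_K2^{-\gamma n}\lambda'^{\,n}$.

Thus any $\kappa_0$ strictly between $\max\{e^\ep,2^{-\gamma}\lambda\}$ and $\lambda$ has the required property.
\end{proof}

\section{The Existence of Weights and of Conformal Measures}

\begin{prop}\label{p:weight}
Under the hypotheses of Theorem~\ref{t:1}, there is a weight for $t$.
\end{prop}

\begin{proof}
If $f$ is hyperbolic, bounded closed subsets of $X=J$ are compact. Then $W=V$ is a weight, with $t'=s$, by \eqref{e:V}.

Now let $P(t)>0$ and fix $\kappa_0<\kappa_1<\kappa_2<\lambda$. We proceed in three steps.

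\medskip\noindent\emph{Step 1: a measurable solution.}
By Proposition~\ref{p:gap}, the function
$$
W_0=\sum_{n\ge0}\kappa_1^{-n}(\one_DL_t)^nF\ge F
$$
is locally bounded on $X$. On $D$ it satisfies $L_tW_0\le\kappa_1W_0$. Outside $D$ we have $W_0=F\ge V$. A preimage of a point of $X\setminus D$ lies outside $D$ or in the compact set $\{z\in J\cap D:|f(z)|\ge R\}\subset X$. In both cases $W_0\le CV$ at this preimage. So $L_tW_0\le CL_tV$ outside $D$. By \eqref{e:V}, $L_tW_0\le CW_0$ on $X$, and $L_tW_0\le\kappa_1W_0$ outside some compact set $K_0=J\cap\{R\le|w|\le R_1\}$.

\medskip\noindent\emph{Step 2: regularity.}
Choose a log-Lipschitz function $a:\C\setminus Q\to(0,1]$ that equals $1$ outside a compact set $K_1\subset\C\setminus Q$ and is so small on $K_0$ that $aL_tW_0\le\kappa_1W_0$ on $X$. Put
$$
W_1=\sum_{n\ge0}\kappa_2^{-n}(aL_t)^nF.
$$
Then $F\le W_1\le CW_0$ and $aL_tW_1\le\kappa_2W_1$. Hence $L_tW_1\le CW_1$ on $X$, and $L_tW_1\le\kappa_2W_1$ outside $K_1$.

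The value $W_1(w)$ is a sum over backward orbits of $w$ of the terms
$$
\kappa_2^{-n}\,a(z_0)\cdots a(z_{n-1})\,\|Df^n(z_n)\|^{-t}F(z_n).
$$
Let $k(w,w')\le4$ and pair the backward orbits of $w$ and $w'$ as in Lemma~\ref{l:koebe}. The logarithms of the last two factors change by at most $Ck(w,w')$. The difference $|\log a(z_i)-\log a(z_i')|$ is at most $C\|Df^i(z_i)\|^{-1}k(w,w')$. It vanishes unless $z_i$ lies in the compact set $\{z\in X:k(z,K_1)\le16\}$. By Lemma~\ref{l:shrink}(2), the sum of these differences is at most $Ck(w,w')$. So $W_1$ is regular.

\medskip\noindent\emph{Step 3: lowering the exponent.}
For small $p>0$ let $W=W_1^{1-p}V^p$ and $t'=(1-p)t+ps$. Then $W$ is regular, $W\ge u_{t'}$ and $W\ge cF$. The last inequality gives $\lambda_t\ge\lambda$. By H\"older's inequality,
$$
L_{t'}W\le(L_tW_1)^{1-p}(L_sV)^p\le CW,
$$
which is (A). Outside $K_1$ the same computation gives
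$$
L_tW\le4^{t-t'}L_{t'}W\le4^{t-t'}\kappa_2^{1-p}\beta^p\,W.
$$
The constant on the right is less than $\lambda$ for small $p$. This is (B).
\end{proof}

For the rest of the paper we fix a weight $W$, with $K$ and $\theta$ as in (B), and we put $\nL=\lambda_t^{-1}\cL$. Condition (B) gives the maximum principle
\begin{equation}\label{e:max}
\|\nL g\|_\infty\le\max\Big\{\sup_K|\nL g|,\ \theta\|g\|_\infty\Big\}.
\end{equation}

\begin{prop}\label{p:nu}
There is a Borel probability measure $\nu$ on $X$ with $\nL^*\nu=\nu$. It is positive on non-empty open subsets of $X$.
\end{prop}

\begin{proof}
For $b>\lambda_t$ let $h_b=\sum_{n\ge0}b^{-n}\cL^n\one$ and $M_b=\sup h_b$. Since
$$
\cL h_b=b(h_b-1)\le b(1-1/M_b)h_b,
$$
we have $\lambda_t\le b(1-1/M_b)$. So $M_b\to\infty$ as $b\downarrow\lambda_t$. Pick $w_b$ with $h_b(w_b)\ge M_b/2$, and define positive functionals of norm one on $C_b(X)$ by
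$$
\nu_b(g)=h_b(w_b)^{-1}\sum_{n\ge0}b^{-n}\cL^ng(w_b).
$$
They satisfy $\nu_b(\cL g)=b\nu_b(g)-b\,g(w_b)/h_b(w_b)$. A weak-$*$ cluster point $\nu$, as $b\downarrow\lambda_t$, therefore satisfies $\nu(\nL g)=\nu(g)$.

Let $g_j\downarrow0$ in $C_b(X)$. For each $n$, Dini's theorem shows that $\nL^ng_j\to0$ uniformly on $K$. By \eqref{e:max}, $\limsup_j\|\nL^ng_j\|_\infty\le\theta^n\|g_1\|_\infty$. Since $\nu(g_j)=\nu(\nL^ng_j)$ and $n$ is arbitrary, $\nu(g_j)\to0$. By the Daniell--Stone theorem, $\nu$ is a measure.

Finally, let $U\subset X$ be open and non-empty. By Fact~\ref{f:blow}, for large $n$ the function $\nL^n\one_U$ is positive on a given compact set of positive measure. So $\nu(U)=\nu(\nL^n\one_U)>0$.
\end{proof}

\section{Uniform Bounds and Two-Norm Inequality}\label{s:bounds}

Write $\nL^ng(w)=\sum_{f^n(z)=w}\omega_n(z)g(z)$. Let $k(w,w')\le1$ and pair the preimages as in Lemma~\ref{l:koebe}. Since $W$ is regular,
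\begin{equation}\label{e:dist}
|\omega_n(z')/\omega_n(z)-1|\le Ck(w,w').
\end{equation}
By compactness and Proposition~\ref{p:nu}, the $k$-balls of any fixed radius centered in $K$ have $\nu$-measure bounded below.

\begin{lem}\label{l:M}
$M:=\sup_n\|\nL^n\one\|_\infty<\infty$.
\end{lem}

\begin{proof}
We have $\nu(\nL^n\one)=1$, so \eqref{e:dist} gives $\nL^n\one\le C$ on $K$ for all $n$. Now use \eqref{e:max} and induction.
\end{proof}

\begin{lem}\label{l:var}
There are $\ep_n\to0$ such that $v_\alpha(\nL^ng)\le C\|g\|_\infty+\ep_n\|g\|_\alpha$ for all $g\in\cH_\alpha$. In particular, $\sup_n\|\nL^n\|_\alpha<\infty$.
\end{lem}

\begin{proof}
For all $z,z'\in X$ we have $|g(z)-g(z')|\le2\|g\|_\alpha k(z,z')^\alpha$. By \eqref{e:dist} and Lemmas~\ref{l:koebe} and~\ref{l:M}, the inequality holds with
$$
\ep_n=C\sup_{w\in X}\sum_{f^n(z)=w}\omega_n(z)\|Df^n(z)\|^{-\alpha}.
$$
Let $j=\lfloor n/3\rfloor$. By (B), the backward orbits with $z_0,\dots,z_{j-1}\notin K$ have total weight at most $M\theta^j$. The same is true of those with $z_{n-j},\dots,z_{n-1}\notin K$. For both kinds we use $\|Df^n(z)\|^{-\alpha}\le4$. Every other orbit visits $K$ at two times at least $n/3$ apart. For these, $\|Df^n(z)\|^{-1}\to0$ uniformly, by Lemmas~\ref{l:koebe} and~\ref{l:shrink}(1). Hence $\ep_n\to0$.
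\end{proof}

\begin{prop}\label{p:two}
There are $N_0$ and $A_0\ge1$ such that
$$
\|\nL^ng\|_\alpha\le\tfrac14\|g\|_\alpha+A_0\,\nu(|g|)\qquad\text{for all }n\ge N_0,\ g\in\cH_\alpha.
$$
\end{prop}

\begin{proof}
Let $0<r<1$. Averaging over the $k$-ball of radius $r$ about a point of $K$, we get for all $j\ge0$
$$
\sup_K|\nL^jg|\le C_r\nu(|g|)+Cr^\alpha\|g\|_\alpha.
$$
By \eqref{e:max}, it follows that $\|\nL^jg\|_\infty\le C_r\nu(|g|)+(Cr^\alpha+\theta^j)\|g\|_\alpha$. With $j=\lfloor n/2\rfloor$, Lemmas~\ref{l:M} and~\ref{l:var} give
$$
\|\nL^ng\|_\alpha\le C\|\nL^jg\|_\infty+C\ep_{n-j}\|g\|_\alpha.
$$
Take first $r$ small and then $n$ large.
\end{proof}

\section{An Invariant Cone, Bowen's Contraction and the Spectral Gap}\label{s:cone}

\subsection{The cone and its contraction}
Let $A=4A_0$. We consider the cone of functions $g\ge0$ with $\|g\|_\alpha\le A\nu(g)$, and its slice
$$
\Lambda=\{g\in\cH_\alpha:\ g\ge0,\ \nu(g)=1,\ \|g\|_\alpha\le A\}.
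$$
By Proposition~\ref{p:two}, for $n\ge N_0$ the operator $\nL^n$ maps $\Lambda$ into itself, and even $\|\nL^ng\|_\alpha\le A/2$. Fix a compactly supported $\psi\in\cH_\alpha$ with $\psi\ge0$ and $\nu(\psi)=1$. It plays the role of the truncated function in \cite{MU15}.

\begin{lem}\label{l:bowen}
There are $N\ge N_0$ and $\eta\in(0,1)$ such that every $g\in\Lambda$ satisfies
$$
\nL^Ng=\eta\psi+(1-\eta)g'\qquad\text{for some }g'\in\Lambda.
$$
\end{lem}

\begin{proof}
Take a compact set $K'\subset X$ that contains the support of $\psi$ and satisfies $A\nu(X\setminus K')\le1/2$. Each $g\in\Lambda$ is at least $1/2$ at some point of $K'$. So $g\ge1/4$ on the $k$-ball of radius $r=(4A)^{-1/\alpha}$ about this point.

Cover $K'$ by finitely many open $k$-balls of radius $r/2$ centered in $K'$. For each of them choose a continuous function $\phi_i:X\to[0,1]$ that is not identically zero and is supported in that ball. Then $g\ge\phi_i/4$ for some $i$. By Fact~\ref{f:blow}, there is $N\ge N_0$ such that all the continuous functions $\nL^N\phi_i$ are positive on $K'$. Hence $\nL^Ng\ge c>0$ on $K'$, with $c$ independent of $g$.

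Choose $\eta$ so small that $\eta\psi\le c$ and $A/2+\eta\|\psi\|_\alpha\le(1-\eta)A$. Then $g'=(\nL^Ng-\eta\psi)/(1-\eta)$ belongs to $\Lambda$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{t:1} and~\ref{t:2}]
The weight is provided by Proposition~\ref{p:weight}. For $g,h\in\Lambda$, the term $\eta\psi$ of Lemma~\ref{l:bowen} cancels in the difference. By induction,
$$
\|\nL^{jN}(g-h)\|_\alpha\le2A(1-\eta)^j.
$$
A real function $g$ with $\nu(g)=0$ and $\|g\|_\alpha\le1$ is the difference of the elements $\one+g$ and $\one$ of $\Lambda$. So $\nL^n$ decays exponentially on the kernel of $\nu$. Applying this to $\nL\one-\one$, we see that $\nL^n\one$ converges in $\cH_\alpha$ to some $\rho\ge0$ with $\nL\rho=\rho$ and $\nu(\rho)=1$. By Fact~\ref{f:blow}, $\rho>0$ everywhere on $X$. Applying it to $g-\nu(g)\rho$, we get
$$
\|\nL^ng-\nu(g)\rho\|_\alpha\le B\vartheta^n\|g\|_\alpha.
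$$
The positive function $u_t/W$ is bounded and regular, so it lies in $\cH_\alpha$. For this function the estimate shows that $\lambda_t^{-n}L_t^nu_t(w)$ has a finite positive limit. Thus $\lambda_t=e^{P(t)}$.

A probability measure $m$ on $X$ is $t$-conformal exactly when the locally finite measure $\nu'=(W/u_t)\,m$ satisfies $\nL^*\nu'=\nu'$. So the normalization $m_t$ of the finite measure $(u_t/W)\,\nu$ is $t$-conformal. Conversely, let $m$ be $t$-conformal. For compactly supported $g\ge0$ in $\cH_\alpha$, Fatou's lemma gives
$$
\nu'(g)=\lim_n\nu'(\nL^ng)\ge\nu(g)\,\nu'(\rho).
$$
Hence $\nu'(\rho)<\infty$ and $\nu'\ge\nu'(\rho)\nu$. Both sides give the same integral to the positive function $\rho$, so they are equal. Therefore $m=m_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:stoch}]
We have
$$
\int(g\circ f^n)\,h\,d\mu_t=\int g\,\nL^n(h\rho)\,d\nu.
$$
This gives invariance and, by Theorem~\ref{t:2}, the decay of correlations. So $\mu_t$ is ergodic. It is equivalent to $m_t$ because $\rho>0$, and uniqueness follows.

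Let $h$ have mean zero. The functions $\nL^n(h\rho)/\rho$ are bounded by $\|h\|_\infty$ and decay exponentially in $L^1(\mu_t)$. Their norms in $L^2(\mu_t)$ are thus summable. This is Gordin's condition \cite{Gor69} for the Central Limit Theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
Fix $t$ in the interval considered, and a weight $W$ for $t$. For complex $\tau$ with $\operatorname{Re}\tau>t'$ let $\cL_\tau g=W^{-1}L_\tau(Wg)$. By (A) and Lemma~\ref{l:koebe}, the operators $\cL_\tau$ and the functions $u_\tau/W$ are locally uniformly bounded in the norm of $\cH_\alpha$. The values $\cL_\tau g(w)$ and $u_\tau(w)$ are holomorphic in $\tau$. By Cauchy's formula, both families are holomorphic in norm.

By Theorem~\ref{t:2}, $e^{P(t)}$ is a simple eigenvalue of $\cL_t$ and the rest of the spectrum lies in a smaller disk. By analytic perturbation theory \cite{Kat66}, this persists for $\tau$ near $t$, with a holomorphic eigenvalue $\lambda_\tau$ and a holomorphic projection $\Pi_\tau$. For fixed $w\in X$,
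$$
\lambda_\tau^{-n}L_\tau^nu_\tau(w)\to W(w)\,\Pi_\tau(u_\tau/W)(w).
$$
The limit is non-zero at $\tau=t$, hence also nearby. So $P(\tau)=\log|\lambda_\tau|$ for real $\tau$ near $t$, and $P$ is real analytic there.
\end{proof}

\end{document}
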